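\documentclass{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Erdos}{Erd\H{o}s}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}{Definition}
\newtheorem*{cubicthm}{Theorem~\ref{thm:cubic}}
\newtheorem*{mainthm}{Theorem~\ref{thm:main}}

\title{Common Subsequences and Distance Preservers\\ in Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A \emph{distance preserver} for $p$ pairs of vertices in a weighted directed graph is a subgraph that retains the exact distance of each pair. Bodwin (2017) proved that $O(n+n^{2/3}p)$ edges suffice in a graph on $n$ vertices, so that $n^{1/3}$ pairs can be preserved with linearly many edges. In undirected graphs the corresponding number of pairs is $n^{1/2}$. The exponent at which directed preservers stop being almost linear has remained open between these two values.

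We prove that this exponent is $1/2$. More generally, any $p$ pairs in any weighted directed graph have a distance preserver with $n^{o(1)}(n+n^{1/2}p)$ edges. The proof views shortest paths as sequences with no common subsequence of length two, and applies the \Erdos-Szekeres Theorem at a series of scales.
\end{abstract}

\newpage
\section{Introduction}

Let $G$ be a directed graph with nonnegative edge weights. A subgraph $H$ is a \emph{distance preserver} for the pairs $(s_1,t_1),\ldots,(s_p,t_p)$ if, for each $i$, the distance from $s_i$ to $t_i$ is the same in $H$ as in $G$. This paper concerns the number of edges that such a subgraph needs in the worst case.

\begin{defn}
We write $f(n,p)$ for the least $m$ such that any $p$ pairs in any weighted directed graph on $n$ vertices have a distance preserver with at most $m$ edges.
\end{defn}

The problem goes back to Coppersmith and Elkin~\cite{CE06}, who proved that $f(n,p)=O(np^{1/2})$ and that $O(n+n^{1/2}p)$ edges suffice in \emph{undirected} graphs. The second bound holds because two unique shortest paths in an undirected graph cannot meet again after they have separated. Directed shortest paths can meet any number of times, as long as they reach the meeting points in opposite orders.

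Three paths cannot pairwise disagree on the order of two vertices. From this Bodwin~\cite{Bod21} deduced that
\begin{equation}
\label{eqn:upper}
f(n,p)=O(n+n^{2/3}p).
\end{equation}
In the other direction, a construction in~\cite{CE06} gives, for $n^{1/2}\le p\le n$,
\begin{equation}
\label{eqn:lower}
f(n,p)=\Omega(n^{2/3}p^{2/3}).
\end{equation}
(The Appendix recalls both arguments.) Hence the largest $a$ with $f(n,n^a)\le n^{1+o(1)}$ lies between $1/3$ and $1/2$. To our knowledge nothing better was known, even for unweighted directed graphs. Our aim is to find this exponent.

\subsection{Our results}

Theorem~\ref{thm:cubic} builds on the work of Beame, Blais, and Huynh-Ngoc~\cite{BBH09} on sets of permutations without long common subsequences. They order a three-dimensional lattice lexicographically in several ways, arranged so that two points which share a block in each of two permutations appear in opposite orders. This is exactly the way in which directed shortest paths are allowed to intersect. Our first result turns three of their permutations into shortest paths, and shows that the behavior of $f(n,p)$ really does change at $p\approx n^{1/3}$.

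\begin{theorem}
\label{thm:cubic}
If $11\le p\le 3n^{1/3}$, then
$
2n+p^3/250\le f(n,p)\le 2n+p^3/6.
$
\end{theorem}

The main theorem of~\cite{BBH09} says that, for permutations, the exponent $1/3$ survives when three is replaced by any constant. One might therefore expect (\ref{eqn:upper}) to be tight. Our main result shows that it is not: up to a factor $n^{o(1)}$, the undirected bound of Coppersmith and Elkin holds in all directed graphs.

\begin{theorem}
\label{thm:main}
For every $\eps>0$ there is a constant $C$ such that, for all $n$ and $p$,
$
f(n,p)\le Cn^{\eps}(n+n^{1/2}p).
$
\end{theorem}

Together with (\ref{eqn:lower}), this determines the exponent:
$$
f(n,n^a)\le n^{1+o(1)} \quad\mbox{if and only if}\quad a\le 1/2 .
$$
The improvement over the earlier bounds is polynomial for every fixed $a\in(1/3,1)$. For example, at $p=n^{1/2}$ the bound falls from $n^{7/6}$ to $n^{1+o(1)}$. The preserver is just the union of the shortest paths after a small perturbation of the weights. We do not know whether the factor $n^{\eps}$ can be removed, so the number of pairs that can be preserved with strictly $O(n)$ edges remains open.

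\subsection{Motivation and other related work}

\paragraph{Graph sparsification.}
Distance preservers are used in the study of additive spanners~\cite{BV16} and hopsets~\cite{KP22}. Hoppenworth, Xu, and Xu~\cite{HXX25} obtained preservers with $\tilde O(n+n^{5/6}p^{2/3})$ edges in unweighted directed graphs. They also gave a reduction from directed to undirected graphs, with a polynomial loss. Neither result gives almost linear size beyond $n^{1/3+o(1)}$ pairs. One consequence of Theorem~\ref{thm:main} is that all distances within a set of $n^{1/4}$ vertices can be preserved with $n^{1+o(1)}$ edges, where (\ref{eqn:upper}) handles $n^{1/6}$ vertices.

\paragraph{Path systems.}
The proof of (\ref{eqn:upper}) uses only the way in which pairs of paths intersect. Bodwin, Hoppenworth, and Trabelsi~\cite{BHT23} showed that it is the best bound obtainable from this information; Appendix~\ref{sec:upper} exhibits the obstruction using the permutations of~\cite{BBH09}. Any improvement must therefore use further properties of shortest paths, such as those studied in~\cite{Bod19}. We access them through potential functions, the roundtrip metric of Cowen and Wagner~\cite{CW04}, and the nested random samples of Thorup and Zwick~\cite{TZ05}.

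\paragraph{Common subsequences.}
By the \Erdos-Szekeres Theorem~\cite{ES35}, a sequence of $N$ reals with no decreasing subsequence longer than $t$ has a nondecreasing subsequence of length at least $N/t$. Two sequences with many shared elements thus have either a long common subsequence or a long reversed one. In~\cite{BBH09}, common subsequences are kept short by making the permutations run in opposite directions within each cell of a partition. The proof of Theorem~\ref{thm:main} resembles this, with the two directions exchanged, and with potentials in place of the algebraic coordinates. The paths are made to run in the same direction near each cell, which keeps reversed subsequences short and so forces long common ones.

\section{Proof of Theorem~\ref{thm:cubic}}

A \emph{directed metric} on a finite set $V$ is a function $d:V\times V\to[0,\infty)$ that satisfies the triangle inequality and vanishes exactly on the diagonal. It need not be symmetric. A \emph{geodesic} is a sequence of distinct points such that $d(u,w)=d(u,v)+d(v,w)$ whenever $u,v,w$ occur in it in this order. Every subsequence of a geodesic is a geodesic.

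\begin{defn}
A family of sequences, each without repeated elements, is \emph{reversing} if no two of its members have a common subsequence of length $2$. An \emph{incidence} is a pair $(x,P)$ in which $P$ is a member and $x$ occurs in $P$. The \emph{size} of the family is its number of incidences.
\end{defn}

The following reduction is implicit in~\cite{Bod21,CE06}.

\begin{proposition}
\label{thm:reduction}
Some directed metric on $n$ points has a reversing family of at most $p$ geodesics whose size is at least $f(n,p)$.
\end{proposition}

\begin{proof}
Take a graph and $p$ pairs that require $f(n,p)$ edges, and discard the pairs that are not joined by a path. Add $\eta 2^i$ to the weight of the $i$-th edge. For small $\eta>0$ the weights are positive, shortest paths are unique, and each of them was also shortest before the change. Then join every ordered pair of distinct vertices by a new edge that is heavier than all the old edges together. The distances now form a directed metric, and the shortest paths that already existed are unaffected.

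The union of the shortest paths of our pairs is a distance preserver in the original graph. Assign each of its edges to one of the paths containing it, and let $P_i$ list, in order, the heads of the edges assigned to the $i$-th path. These sequences are geodesics of total length at least $f(n,p)$. Suppose that $u$ precedes $v$ in both $P_i$ and $P_j$. Then both paths contain the unique shortest path from $u$ to $v$, so they enter $v$ along the same edge. This edge is assigned to both paths, and so $i=j$.
\end{proof}

\begin{cubicthm}[Restated]
If $11\le p\le 3n^{1/3}$, then
$$
2n+p^3/250\le f(n,p)\le 2n+p^3/6.
$$
\end{cubicthm}

\begin{proof}
The upper bound is Bodwin's argument~\cite{Bod21}. Three members of a reversing family share at most one point, since two of the three would agree on the order of any two shared points. If $\deg v$ is the number of members containing $v$, then
\begin{equation}
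\label{eqn:triples}
\sum_v\binom{\deg v}{3}\le\binom p3 .
\end{equation}
As $\deg v\le 2+\binom{\deg v}{3}$, the size is at most $2n+p^3/6$, and Proposition~\ref{thm:reduction} applies.

For the lower bound let $q=\lfloor (p-2)/3\rfloor$, so that $q\ge3$, $q\ge p/5$, and $q^3<n$. Following~\cite[Theorem~1]{BBH09}, order $[q]^3$ lexicographically in three ways, with the direction of each coordinate given by the signs
$$
(+,+,+),\qquad (+,-,-),\qquad (-,-,+),
$$
which come from three rows of a Hadamard matrix of order $4$. Restrict the $i$-th order to each of the $q$ planes on which the $i$-th coordinate is constant, and join consecutive points. We obtain $3q$ edge-disjoint paths, whose edges we weight as follows, with $W=q^3$:
$$
\begin{array}{lllll}
i=1: & (x,y,z)\to(x,y,z+1) & \mbox{weight }1, & (x,y,q)\to(x,y+1,1) & \mbox{weight }W;\\
i=2: & (x,y,z)\to(x,y,z-1) & \mbox{weight }1, & (x,y,1)\to(x+1,y,q) & \mbox{weight }W^2;\\
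i=3: & (x,y,z)\to(x,y-1,z) & \mbox{weight }W, & (x,1,z)\to(x-1,q,z) & \mbox{weight }W^2.
\end{array}
$$
A simple path has fewer than $W$ edges. A shortest path therefore minimizes first its number of edges of weight $W^2$, then of weight $W$, and then of weight $1$. We check that each of the $3q$ paths is the unique shortest path between its ends.
\begin{itemize}
\item From $(x,1,1)$ to $(x,q,q)$, the minimum uses no edge of weight $W^2$ and $q-1$ edges of weight $W$, all of which increase $y$. For each value of $y$ it must then raise $z$ from $1$ to $q$.
\item From $(1,y,q)$ to $(q,y,1)$, the minimum uses $q-1$ edges of weight $W^2$, all of which increase $x$, and none of weight $W$. For each value of $x$ it must then lower $z$ from $q$ to $1$.
\item From $(q,q,z)$ to $(1,1,z)$, the minimum uses $q-1$ edges of weight $W^2$, all of which decrease $x$. For each value of $x$ it must then lower $y$ from $q$ to $1$, and it uses no edge of weight $1$.
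\end{itemize}
These $3q$ pairs thus require $3q(q^2-1)$ edges. Place the other $n-q^3$ vertices on a separate path with unit edges in both directions, and add the two ordered pairs of its ends. Altogether $3q+2\le p$ pairs require $2n+q^3-3q-2\ge 2n+q^3/2$ edges.
\end{proof}

\section{Main result}

\begin{mainthm}[Restated]
For every $\eps>0$ there is a constant $C$ such that, for all $n$ and $p$,
$$
f(n,p)\le C\big(n^{1+\eps}+n^{1/2+\eps}p\big).
$$
\end{mainthm}

The proof rests on two devices: a hierarchy of partitions of the points into cells, and a potential function for each cell. We show that in a smallest counterexample, pairs of geodesics visit many common cells at every level. Potentials for the coarser levels prevent these cells from being visited in opposite orders, so many of them are visited in the same order. Such common subsequences in turn provide potentials for the current level. At the last level the cells are single points, and a common subsequence is a contradiction.

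Assume that $\eps\le1/2$. By Proposition~\ref{thm:reduction}, it is enough to prove that every reversing family of at most $p$ geodesics on $n$ points has size at most $C(n^{1+\eps}+n^{1/2+\eps}p)$. We use induction on $n$. The size is at most $np$, so the claim holds when $n\le C$. Suppose that it holds for fewer than $n$ points, and that some reversing family of $p$ geodesics in $(V,d)$, with $|V|=n$, has size
\begin{equation}
\label{eqn:counter}
E>C\big(n^{1+\eps}+n^{1/2+\eps}p\big).
\end{equation}
We will reach a contradiction whenever $C\ge 1$ and $n$ exceeds a threshold that depends only on $\eps$. The theorem follows on taking $C$ to be this threshold. Set
$$
k_0=\lceil 2/\eps\rceil,\qquad K=\lceil (k_0+2)/\eps\rceil,\qquad M=n^{1/K},\qquad \lambda=2\ln n.
$$
We write $a\lesssim b$ if $a\le(\log n)^{O(1)}b$. Here and in the $o(\cdot)$ notation, the implied bounds depend only on $\eps$, and not on $C$ or $p$. A \emph{subfamily} is obtained by deleting sequences and incidences. It is again a reversing family of geodesics.

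\paragraph{Potentials.}
The \emph{roundtrip distance} $r(u,v)=d(u,v)+d(v,u)$ is a metric on $V$. A \emph{potential} is a function $\phi:V\to\mathbb{R}$ with $\phi(v)-\phi(u)\le d(u,v)$ for all $u,v$. Examples are $d(z,\cdot)$ and $-d(\cdot,z)$ for $z\in V$. The \emph{slack} of $\phi$ is
$$
\sigma_\phi(u,v)=d(u,v)+\phi(u)-\phi(v).
$$
The triangle inequality gives
$$
0\le\sigma_\phi(u,v)\le r(u,v),\qquad |\phi(u)-\phi(v)|\le r(u,v),
$$
$$
|d(u,v)-d(u',v')|\le r(u,u')+r(v,v').
$$
If $u,v,w$ occur in this order on a geodesic, then also
\begin{equation}
\label{eqn:along}
\sigma_\phi(u,w)=\sigma_\phi(u,v)+\sigma_\phi(v,w)
\quad\mbox{and}\quad
\max\{r(u,v),r(v,w)\}\le r(u,w).
\end{equation}
By the slack \emph{between} two points of a geodesic we mean $\sigma_\phi(u,v)$, where $u$ is the earlier of the two. Replacing $d(u,v)$ by $d(v,u)$, reversing every sequence, and negating every potential changes neither $r$ nor these slacks. We refer to this symmetry as \emph{reversal}.

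\paragraph{Cells.}
Given nonempty sets $V=Z_K\supseteq Z_{K-1}\supseteq\cdots\supseteq Z_{k_0}$, let
$$
\rho_k(v)=\min_{z\in Z_k}r(v,z),
$$
and put $\rho_{k_0-1}=\infty$. Then $\rho_k\le\rho_{k-1}$, and $|\rho_k(u)-\rho_k(v)|\le r(u,v)$ for $k\ge k_0$.

\begin{proposition}
\label{thm:centers}
The sets can be chosen so that $1\le|Z_k|\le\lambda M^k$ for all $k$, and so that for all $v\in V$ and $k>k_0$ the ball $\{u: r(u,v)<\rho_{k-1}(v)\}$ contains at most $\lambda M$ points of $Z_k$ and at most $s_k=\lambda nM^{1-k}$ points of $V$.
\end{proposition}

\begin{proof}
As in~\cite{TZ05}, form $Z_{k-1}$ by keeping each point of $Z_k$ independently with probability $1/M$. The expected size of $Z_k$ is $M^k$, so the conditions on $|Z_k|$ fail with probability at most $K/\lambda+e^{-M^{k_0}}$. If the ball contains more than $\lambda M$ points of $Z_k$, then the $\lfloor\lambda M\rfloor+1$ points of $Z_k$ nearest to $v$ (with ties broken in a fixed way) all lie outside $Z_{k-1}$. Given $Z_k$, this has probability at most $e^{-\lambda}=n^{-2}$. The same argument applies to the points of $V$, which lie in $Z_{k-1}$ independently with probability $M^{k-1}/n$. The total probability of failure is $o(1)$.
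\end{proof}

Fix such sets, and call the points of $Z_k$ the \emph{centers} of level $k$. Let $c_K(v)=v$, and let $c_{k-1}(v)$ be the point of $Z_{k-1}$ nearest to $c_k(v)$ in the metric $r$, with ties broken in a fixed way. The \emph{cells} of level $k$ are the fibers of $c_k$. Two points in the same cell of level $k$ are in the same cell of every level $j<k$. Put $\delta_k(v)=r(v,c_k(v))$. Since $\delta_K(v)=0$ and $\delta_{k-1}(v)\le2\delta_k(v)+\rho_{k-1}(v)$, we have
\begin{equation}
\label{eqn:delta}
\delta_k(v)\le (2^{K-k}-1)\rho_k(v)\le 2^K\rho_k(v).
\end{equation}
For $k>k_0$ and $c\in Z_k$, the \emph{core} of $c$ at level $k$ is
$$
\{v:\ c_k(v)=c \mbox{ and } r(v,c)<\rho_{k-1}(c)/100\}.
$$
The cores of level $k$ are disjoint, and by Proposition~\ref{thm:centers} each has at most $s_k$ points. The nonempty cores of level $K$ are the singletons outside $Z_{K-1}$.

The next definition expresses that the geodesics passing through a cell all run in the same direction near it.

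\begin{defn}
An incidence $(x,P)$ is \emph{$k$-aligned} with a potential $\phi$ if, for every $y$ in $P$ with $r(x,y)\le\rho_{k-1}(x)/10$, the slack of $\phi$ between $x$ and $y$ is at most $20\delta_k(x)$. A family is \emph{$k$-aligned} if there are potentials $(\phi_c)_{c\in Z_k}$ such that every incidence $(x,P)$ is $k$-aligned with $\phi_{c_k(x)}$.
\end{defn}

This property passes to subfamilies. We first obtain it at level $k_0$. The following lemma is the only place where the induction hypothesis is used.

\begin{lemma}
\label{thm:start}
There is a $k_0$-aligned subfamily, consisting of $p'\ge1$ sequences, such that
\begin{enumerate}
\item[(a)] no sequence contains a point of $Z_{K-1}$;
\item[(b)] for $k_0<k\le K$, no sequence has more than $T_k=2Cs_k^{1/2+\eps}$ points in one core of level $k$;
\item[(c)] its size is $\gtrsim nM^2+Cp'n^{1/2+\eps}$.
\end{enumerate}
\end{lemma}

\begin{proof}
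Since $|Z_{K-1}|\le\lambda n/M<n$, the induction hypothesis and (\ref{eqn:counter}) show that there are at most $(\lambda/M)^{1/2}E=o(E)$ incidences on $Z_{K-1}$. Delete them.

Let $X$ be a core of level $k$, so that $|X|\le s_k\le\lambda n/M$. Restrict to $X$ the sequences that have more than $T_k$ points in $X$, and let $h$ be the size of the resulting family. It has at most $h/T_k$ members, so by induction
$$
h\le C|X|^{1+\eps}+C|X|^{1/2+\eps}\,h/T_k\le C|X|^{1+\eps}+h/2 .
$$
Thus $h\le2C|X|(\lambda n/M)^\eps$. The sum over all cores of all levels is at most $2KCn(\lambda n/M)^\eps=o(E)$. Delete these incidences as well. Now (a) and (b) hold, and at least $E/2$ incidences remain.

In each nonempty sequence $P$, choose a point $x_P$ that minimizes $\delta_{k_0}$, and let $c=c_{k_0}(x_P)$. Replace $P$ by the longer of its final segment starting at $x_P$ and its initial segment ending at $x_P$. In the first case let $\phi=d(c,\cdot)$. Every remaining point $u$ of $P$ satisfies
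$$
\sigma_\phi(x_P,u)=d(x_P,u)+d(c,x_P)-d(c,u)\le r(x_P,c)=\delta_{k_0}(x_P).
$$
By (\ref{eqn:along}) and the choice of $x_P$, every incidence of $P$ is $k_0$-aligned with $\phi$. In the second case the same holds for $\phi=-d(\cdot,c)$, by reversal.

Group the sequences according to their potentials. There are $J\le2\lambda M^{k_0}$ groups, each of them $k_0$-aligned, and their sizes add up to at least $E/4$. By averaging, some group has size at least $(E/8)(1/J+p'/p)$, where $p'$ is its number of sequences. Since $n^\eps\ge M^{k_0+2}$, this and (\ref{eqn:counter}) give (c).
\end{proof}

Fix this family and the number $p'$. Its subfamilies inherit (a) and (b), and we call one of them \emph{large} if it also satisfies (c). The exponent of $\log n$ hidden in (c) will be increased $O(K)$ times.

\paragraph{Aligning the next level.}
Let $k_0<k\le K$, and let $\cF$ be a subfamily that is $j$-aligned for all $k_0\le j<k$. Until the end of Lemma~\ref{thm:anchor}, centers and cores are those of level $k$, and sequences are members of $\cF$. Write $R_c=\rho_{k-1}(c)$.

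A \emph{visit} is a pair $(P,c)$ such that $P$ contains a point of the core of $c$. Let $P(c)$ be such a point nearest to $c$, and put $\delta(P,c)=r(P(c),c)<R_c/100$. A \emph{meeting} of an ordered pair $(P,Q)$ of distinct members of $\cF$ is a center $c$ that both visit and that satisfies $\delta(Q,c)\le\delta(P,c)$.

Two visited centers $c,c'$ are \emph{far} if $r(c,c')\ge\max\{R_c,R_{c'}\}$. By Proposition~\ref{thm:centers}, each visited $c$ has at most $\lambda M-1$ other centers at roundtrip distance less than $R_c$. On any set of $b$ visited centers, the pairs that are not far thus form a graph of average degree at most $2\lambda M-2$. By Tur\'an's Theorem,
\begin{equation}
\label{eqn:far}
\mbox{any $b$ visited centers include at least $b/(2\lambda M)$ that are pairwise far.}
\end{equation}

Alignment at the earlier levels rules out long reversed subsequences.

\begin{lemma}
\label{thm:reversed}
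Let $a_1,\ldots,a_t$ be pairwise far meetings of $(P,Q)$. Suppose that the points $P(a_1),\ldots,P(a_t)$ occur in this order in $P$, and that $Q(a_t),\ldots,Q(a_1)$ occur in this order in $Q$. Then $t<t_0$, where $t_0=4^{K(K+11)+1}$.
\end{lemma}

\begin{proof}
Write $x_i=P(a_i)$, $y_i=Q(a_i)$, and $r_{i\ell}=r(a_i,a_\ell)$. For $\ell\ne i$, both $x_i$ and $y_i$ are within roundtrip distance $R_{a_i}/100\le r_{i\ell}/100$ of $a_i$. Define
$$
g_i=d(x_1,x_i)+d(y_i,y_1).
$$
Since $P$ and $Q$ are geodesics, for $i<\ell$ we have
\begin{equation}
\label{eqn:line}
g_\ell-g_i=d(x_i,x_\ell)+d(y_\ell,y_i)\in[0.96\,r_{i\ell},\ 1.04\,r_{i\ell}].
\end{equation}
In particular, the $g_i$ are distinct. Moreover, every potential $\phi$ satisfies
\begin{equation}
\label{eqn:slack}
\sigma_\phi(x_i,x_\ell)+\sigma_\phi(y_\ell,y_i)\ge g_\ell-g_i-r(x_i,y_i)-r(x_\ell,y_\ell)\ge0.92\,r_{i\ell}.
\end{equation}

We claim that for all $i\ne\ell$, in either order, there is a $j$ with $k_0\le j<k$ and
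\begin{equation}
\label{eqn:window}
\rho_j(a_i)/25\le|g_\ell-g_i|\le50\cdot2^K\rho_j(a_i).
\end{equation}
Let $j\ge k_0$ be least such that $r_{i\ell}>\rho_j(a_i)/20$. Then $j<k$, because $r_{i\ell}\ge\rho_{k-1}(a_i)>0$. The left inequality in (\ref{eqn:window}) follows from (\ref{eqn:line}). By the minimality of $j$,
$$
r(x_i,x_\ell)\le1.02\,r_{i\ell}\le0.051\,\rho_{j-1}(a_i)\le\rho_{j-1}(x_i)/10,
$$
where the last step uses $r(x_i,a_i)\le\rho_{j-1}(a_i)/100$. In the same way, $r(y_i,y_\ell)\le\rho_{j-1}(y_i)/10$. The points $x_i$ and $y_i$ lie in the same cell of level $k$, hence of level $j$. So $(x_i,P)$ and $(y_i,Q)$ are $j$-aligned with the same potential. By (\ref{eqn:slack}) and (\ref{eqn:delta}),
$$
0.92\,r_{i\ell}\le20\delta_j(x_i)+20\delta_j(y_i)\le40.4\cdot2^K\rho_j(a_i).
$$
With (\ref{eqn:line}), this gives the right inequality in (\ref{eqn:window}).

Now suppose that $t\ge4^h$, where $h=K(K+11)+1$. Let $S_1=\{g_1,\ldots,g_t\}$. Given $S_m$, of diameter $\Delta_m$, cover it by four intervals of length $\Delta_m/4$, and let $S_{m+1}$ be its largest intersection with one of them. Then $|S_h|\ge4$, so $\Delta_1,\ldots,\Delta_h$ are positive. Fix $g_i\in S_h$. For each $m\le h$, some point of $S_m$ is at a distance $D_m\in[\Delta_m/2,\Delta_m]$ from $g_i$, and $D_{m+1}\le D_m/2$. The endpoints of each interval in (\ref{eqn:window}) have ratio less than $2^{K+11}$, so the interval contains at most $K+11$ of the $D_m$. For our fixed $i$ there are at most $K$ such intervals, which contradicts the value of $h$.
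\end{proof}

We now turn to common subsequences. A meeting $c$ of $(P,Q)$ is \emph{forward anchored} at a point $z$ of $Q$ if there are two further meetings $c',c''$ of $(P,Q)$ such that
\begin{itemize}
\item $c'$ is far from $c$, and $\delta(P,c')$ and $\delta(P,c'')$ are at most $\delta(P,c)$;
\item $P(c),P(c'),P(c'')$ occur in this order in $P$;
\item $Q(c),Q(c'),z,Q(c'')$ occur in this order in $Q$, where $z$ may equal $Q(c')$ or $Q(c'')$.
\end{itemize}
It is \emph{backward anchored} at $z$ if the same holds with both orders reversed. The meeting is \emph{good} if it is anchored, in either way, at a point whose position in $Q$ differs from that of $Q(c)$ by a power of $2$ (possibly $2^0$). Otherwise it is \emph{bad}.

\begin{lemma}
\label{thm:bad}
Every ordered pair $(P,Q)$ has $\lesssim M$ bad meetings.
\end{lemma}

\begin{proof}
Suppose there are $b$ of them. By (\ref{eqn:far}), at least $b/(2\lambda M)$ are pairwise far. By Lemma~\ref{thm:reversed} and the \Erdos-Szekeres Theorem, at least $b/(2\lambda Mt_0)$ of these occur in the same order in $P$ and in $Q$. A second application of that theorem gives a subsequence of length $t\ge(b/(2\lambda Mt_0))^{1/2}$ along which $\delta(P,\cdot)$ is monotone. List it as $a_1,\ldots,a_t$, in the common order or in its reverse, so that $\delta(P,a_i)$ is nonincreasing.

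Let $h_i$ be the absolute difference between the positions of $Q(a_i)$ and $Q(a_t)$ in $Q$, and let $i\le t-2$. If the interval $[h_i-h_{i+1},h_i]$ contained a power of $2$, then $a_i$ would be good, with $c'=a_{i+1}$ and $c''=a_t$. Since $(h_i/2,h_i]$ does contain a power of $2$, it follows that $h_{i+1}<h_i/2$. As $h_1<n$ and $h_{t-1}\ge1$, we get $t\le\log_2n+2$. Hence $b\le2\lambda Mt_0(\log_2n+2)^2$.
\end{proof}

An anchor supplies a potential that depends only on the anchor and its direction.

\begin{lemma}
\label{thm:anchor}
Let $c$ be a meeting of $(P,Q)$, and let $v$ be a point of $P$ in the core of $c$. If $c$ is forward anchored at $z$, then $(v,P)$ is $k$-aligned with $-d(\cdot,z)$. If $c$ is backward anchored at $z$, then $(v,P)$ is $k$-aligned with $d(z,\cdot)$.
\end{lemma}

\begin{proof}
By reversal it suffices to treat the forward case. Let $\phi=-d(\cdot,z)$ and $\delta=\delta(P,c)$. Write $x,x',x''$ for $P(c),P(c'),P(c'')$, and $y',y''$ for $Q(c'),Q(c'')$. By the definitions of a meeting and of an anchor, $r(x',y')$ and $r(x'',y'')$ are at most $2\delta$. Since $z$ lies between $y'$ and $y''$ on the geodesic $Q$,
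$$
d(x',z)+d(z,x'')\le d(x',y')+d(y',y'')+d(y'',x'')\le d(x',x'')+4\delta.
$$
For any $u$ that precedes $x'$ in $P$,
$$
d(u,x')+d(x',x'')=d(u,x'')\le d(u,z)+d(z,x'').
$$
Adding the two inequalities gives
$$
\sigma_\phi(u,x')=d(u,x')+d(x',z)-d(u,z)\le4\delta.
$$
By (\ref{eqn:along}), the slack between any two points of $P$ that precede $x'$ is at most $4\delta\le4\delta_k(v)$.

It remains to show that every point $u$ of $P$ with $r(u,v)\le\rho_{k-1}(v)/10$, including $v$ itself, precedes $x'$. Both $v$ and $x$ lie in the core of $c$, so $\rho_{k-1}(v)\le1.01R_c$ and
$$
r(x,u)\le0.02R_c+0.101R_c<0.98R_c\le0.98\,r(c,c')\le r(x,x').
$$
If $u$ were equal to $x'$ or came after it, (\ref{eqn:along}) would give $r(x,x')\le r(x,u)$.
\end{proof}

We can now advance by one level.

\begin{lemma}
\label{thm:step}
Let $k_0<k\le K$, and let $\cF$ be a large subfamily that is $j$-aligned for all $k_0\le j<k$. Then $k<K$, and $\cF$ has a large subfamily that is $k$-aligned.
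\end{lemma}

\begin{proof}
Suppose first that at least half of the incidences of $\cF$ are at points outside the cores of level $k$. By (a), this is possible only if $k<K$. For such a point $x$, with $c=c_k(x)$, we have
$$
\rho_{k-1}(x)\le\rho_{k-1}(c)+\delta_k(x)\le101\,\delta_k(x).
$$
Slack never exceeds roundtrip distance, so every incidence at $x$ is $k$-aligned with every potential. These incidences form the required subfamily.

Otherwise, keep only the incidences at points of the cores. Group the visits $(P,c)$ dyadically by the number of points of $P$ in the core of $c$, and keep the group with the most incidences. The resulting family, which we still call $\cF$, is large, and the numbers of incidences in its visits differ by a factor of at most $2$. Meetings and positions now refer to this family.

Let $N$ be the number of visits. Each has at most $\min\{s_k,T_k\}$ incidences, by (b). Since $\cF$ is large and $\eps(k-1)\ge2$,
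\begin{equation}
\label{eqn:visits}
N\gtrsim\frac{nM^2}{s_k}\gtrsim M^{k+1}
\qquad\mbox{and}\qquad
N\gtrsim p'\Big(\frac n{s_k}\Big)^{1/2+\eps}\gtrsim p'M^{(k+3)/2}.
\end{equation}

Let $p_c$ be the number of sequences that visit $c$, and let $b_c$ be the number of ordered pairs for which $c$ is a bad meeting. At least $\binom{p_c}2-b_c$ ordered pairs $(P,Q)$ have $c$ as a good meeting. Label each of them by $Q$ and by the signed offset, a power of $2$ in absolute value, of one of its anchors from $Q(c)$. There are at most $Lp_c$ labels, where $L=2(\log_2n+1)$.

At each center $c$, choose a most frequent label, and keep only the visits $(P,c)$ for which some pair $(P,Q)$ has this label. If $c$ is not a good meeting of any pair, keep none. The label determines the anchor and its direction. By Lemma~\ref{thm:anchor}, the incidences of the kept visits therefore form a $k$-aligned family.

The number of visits kept at $c$ is at least
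$$
\frac1L\Big(\frac{p_c-1}2-\sqrt{b_c}\Big).
$$
Indeed, if $p_c>\sqrt{b_c}$ this follows from $b_c/p_c\le\sqrt{b_c}$, and otherwise the expression is negative. By the Cauchy--Schwarz inequality, the total number kept is at least
$$
\frac1L\bigg(\frac N2-\frac{|Z_k|}2-\Big(|Z_k|\sum_cb_c\Big)^{1/2}\bigg).
$$
We have $|Z_k|\lesssim M^k$, and Lemma~\ref{thm:bad} gives $\sum_cb_c\lesssim M(p')^2$. The two subtracted terms are thus $\lesssim M^k$ and $\lesssim p'M^{(k+1)/2}$. By (\ref{eqn:visits}) both are $\lesssim N/M$, and hence $o(N)$. So at least $N/(4L)$ visits are kept. They carry at least a $1/(8L)$ fraction of the incidences, and the subfamily is large.

In particular, some pair $(P,Q)$ has a good meeting. If $k=K$, then $P(c)=Q(c)=c$ for every meeting $c$. The three meetings in the definition of an anchor would then form a common subsequence of $P$ and $Q$, which is impossible in a reversing family. Hence $k<K$.
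\end{proof}

Start from the family of Lemma~\ref{thm:start}, and apply Lemma~\ref{thm:step} for $k=k_0+1,\ldots,K$ in turn. The last application gives $K<K$. So no family satisfies (\ref{eqn:counter}), which completes the induction and the proof of Theorem~\ref{thm:main}.

\begin{thebibliography}{10}

\bibitem{BBH09}
Paul Beame, Eric Blais, and Dang-Trinh Huynh-Ngoc.
\newblock Longest common subsequences in sets of permutations.
\newblock arXiv:0904.1615, 2009.

\bibitem{Bod19}
Greg Bodwin.
\newblock On the structure of unique shortest paths in graphs.
\newblock In {\em Proceedings of SODA}, 2019.

\bibitem{Bod21}
Greg Bodwin.
\newblock New results on linear size distance preservers.
\newblock {\em SIAM Journal on Computing}, 50(2), 2021.
\newblock Preliminary version in SODA 2017.

\bibitem{BHT23}
Greg Bodwin, Gary Hoppenworth, and Ohad Trabelsi.
\newblock Bridge girth: A unifying notion in network design.
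\newblock In {\em Proceedings of FOCS}, 2023.

\bibitem{BV16}
Greg Bodwin and Virginia Vassilevska~Williams.
\newblock Better distance preservers and additive spanners.
\newblock In {\em Proceedings of SODA}, 2016.

\bibitem{CE06}
Don Coppersmith and Michael Elkin.
\newblock Sparse sourcewise and pairwise distance preservers.
\newblock {\em SIAM Journal on Discrete Mathematics}, 20(2):463--501, 2006.

\bibitem{CW04}
Lenore~J. Cowen and Christopher~G. Wagner.
\newblock Compact roundtrip routing in directed networks.
\newblock {\em Journal of Algorithms}, 50(1):79--95, 2004.

\bibitem{ES35}
Paul Erd\H{o}s and George Szekeres.
\newblock A combinatorial problem in geometry.
\newblock {\em Compositio Mathematica}, 2:463--470, 1935.

\bibitem{HXX25}
Gary Hoppenworth, Yinzhan Xu, and Zixuan Xu.
\newblock New separations and reductions for directed preservers and hopsets.
\newblock In {\em Proceedings of SODA}, 2025.

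\bibitem{KP22}
Shimon Kogan and Merav Parter.
\newblock Having hope in hops: New spanners, preservers and lower bounds for hopsets.
\newblock In {\em Proceedings of FOCS}, 2022.

\bibitem{TZ05}
Mikkel Thorup and Uri Zwick.
\newblock Approximate distance oracles.
\newblock {\em Journal of the ACM}, 52(1):1--24, 2005.

\end{thebibliography}

\appendix

\section{Combinatorial upper bound on $f(n,p)$}
\label{sec:upper}

Bodwin's bound (\ref{eqn:upper}) holds for all reversing families, whether or not they consist of geodesics. We recall its proof, and then show that Theorem~\ref{thm:main} has no analogue in this generality. That fact is known from~\cite{BHT23}. The example below consists of the blocks of the permutations in~\cite[Section~3]{BBH09}, without the reduction modulo a prime.

\begin{proposition}
A reversing family of $p$ sequences on $n$ points has size at most $2n+n^{2/3}p$. For all positive integers $k$ and $s$, there is a reversing family on $n=(ks)^3$ points with size $kn$ and at most $5k^2n^{1/3}$ members.
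\end{proposition}

\begin{proof}
Let $e_v=\max\{\deg v-2,0\}$. Then $\sum_v e_v^3\le p^3$ by (\ref{eqn:triples}), and H\"older's inequality gives $\sum_ve_v\le n^{2/3}p$.

For the example, take the points $(x,y,z)\in[s]\times[ks]\times[k^2s]$. For each $j\in[k]$, divide them into at most $5k^2s$ blocks according to the value of $j^2x+2jy+2z$. Sort each block by $jx+y$, breaking ties by $x$. Suppose that two distinct points, with difference $(u,v,w)$, share a block for two indices $i\ne j$. Subtracting the two equations gives $(i+j)u+2v=0$. Here $u\ne0$, since otherwise $v=w=0$ as well. Then
$$
iu+v=(i-j)u/2\qquad\mbox{and}\qquad ju+v=(j-i)u/2
$$
have opposite signs, so the two blocks list the points in opposite orders.
\end{proof}

\section{Lower bound on $f(n,p)$}
\label{sec:lower}

The bound (\ref{eqn:lower}) is due to Coppersmith and Elkin~\cite{CE06}, who derived it from configurations of points and lines with many incidences. We include a short version because it is what makes the exponent $1/2$ optimal.

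\begin{proposition}
If $n^{1/2}\le p\le n$, then $f(n,p)=\Omega(n^{2/3}p^{2/3})$.
\end{proposition}

\begin{proof}
Let $n$ be large, and put $k=\lfloor(p^2/n)^{1/3}\rfloor$ and $a=\lfloor(n/(2k))^{1/2}\rfloor\ge2$. The grid $[a]\times[2ak]$ has at most $n$ points. For each $m\in[k]$ and $b\in[ak]$, join the points $(x,mx+b)$, $x=1,\ldots,a$, by a directed path, and weight each edge by its Euclidean length. These $ak^2\le p$ paths are edge-disjoint. Each is straight, and so is the unique shortest path between its ends. A preserver for these pairs therefore has $a(a-1)k^2=\Omega(nk)=\Omega(n^{2/3}p^{2/3})$ edges.
\end{proof}

\end{document}
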